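\documentclass[11pt]{article}
\usepackage{times}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\OPT}{\mathbf{OPT}}
\newcommand{\E}{\mathrm{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Constant-Competitive Truthful Auction for Expiring Items}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A seller has $m$ identical items, one for each time slot, and an item that is not used in its slot is lost. Bidders arrive online. Each wants one item between his arrival and his deadline, and the goal is to maximize social welfare. Lavi and Nisan showed that when deadlines are private and may be overstated, deterministic truthful mechanisms achieve only a trivial approximation. Cole, Dobzinski and Fleischer gave a randomized truthful $O(\log m)$-approximation and a lower bound of $2$, which left open whether a constant is possible.

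We show that it is. Our mechanism is truthful for every outcome of its coin flips, even when arrival times are private along with values and deadlines. It charges each winner at the moment he is served, and it needs no prior distribution and no bound on the values. The mechanism sometimes makes a bidder wait although he is already certain to win. We prove that this is necessary: truthful mechanisms that never do so lose a factor of $\Omega(\log m/\log\log m)$.
\end{abstract}

\section{Introduction}

Many goods must be used at a fixed time or not at all. A seat on a shuttle, a transmission slot on a link and an hour on a server are of this kind. Their buyers appear over time and can wait for a while, but only they know for how long. The standard model of such a market is the auction for \emph{expiring items} \cite{LN05,HKMP05}, one of the basic problems of online mechanism design (see the survey \cite{Par07}).

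Without incentives the problem is easy: giving each item to the highest bidder who is still waiting yields half of the optimal welfare. To make this rule truthful in the values, one must charge each winner the lowest bid with which he would have won. That price falls as his deadline grows, so he gains by pretending to be patient. For example, suppose that two bidders with values $10$ and $9$ both need the first item, and that nobody else comes. If the first bidder claims that the second item would also do, he still receives the first item, and his price drops from $9$ to $0$.

Lavi and Nisan \cite{LN05} proved that no deterministic mechanism escapes this difficulty. Cole, Dobzinski and Fleischer \cite{CDF08} used randomization to obtain an $O(\log m)$-approximation for $m$ items, and proved a lower bound of $2$. To our knowledge, whether the loss must grow with $m$ has remained open since.

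For our lower bound we draw on the work of Babaioff, Blumrosen and Roth \cite{BBR09} on a different market, in which the bidders are fixed and the supply may end at any moment. Their central observation is that truthfulness constrains \emph{when} a bidder is served as well as what he pays. In their model each bidder must be assigned one item and one threshold, both independent of his bid, and no such assignment works at all scales of the supply.

A private deadline acts like a personal end of the supply, and we show that one item per bidder is again too few. Here, however, the seller knows that future items will exist and can promise them. This lets us give each bidder bid-independent offers at \emph{every} time scale. A bidder who qualifies early is promised an item, but receives it only when no later offer can lower his price.

\subsection{Our Results}

Call a mechanism \emph{eager} if a bidder who would win with some deadline is still served by that deadline when he reports a later one. A natural example enters each bidder in a second-price auction for a single item, chosen independently of his value and deadline. Our first result shows that the logarithmic loss is almost unavoidable in this class.

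\vspace{2mm}\noindent{\bf Theorem:} \emph{No truthful eager mechanism, even a randomized one, achieves an $o(\log m/\log\log m)$ approximation to social welfare.}
\vspace{2mm}

Our main result is that general truthful mechanisms do not suffer this loss.

\vspace{2mm}\noindent{\bf Theorem:} \emph{There is a randomized truthful mechanism for expiring items that achieves a constant approximation to social welfare.}
\vspace{2mm}

Truthfulness holds for every realization of the randomness. A bidder may misreport his value, move his deadline in either direction, and delay his arrival. The last of these deviations is not part of the model of \cite{CDF08}, so the theorem applies to that model in particular. The mechanism is prompt, runs in time polynomial in $m$ and the number of bidders, and does not need to know $m$.

The constant that we prove is very large, $10^{11}$, and we have not tried to optimize it. The theorem determines the order of growth of the optimal ratio. Finding the best constant remains open.

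\subsection{Related Work}

The closest results are those of Lavi and Nisan \cite{LN05} and of Cole, Dobzinski and Fleischer \cite{CDF08} described above. The former also obtain a constant approximation under a solution concept weaker than dominant strategies. The latter introduce prompt mechanisms, and give constant approximations when only values are private. Assigning bidders to items at random and auctioning each item separately is a technique of that paper.

Other constant approximations rely on restricting the bidders. Hajiaghayi, Kleinberg, Mahdian and Parkes \cite{HKMP05} obtain a truthful $2$-approximation when deadlines cannot be overstated. In job scheduling, Porter \cite{Por04} makes overstatement useless by withholding the output of a job until its reported deadline. An expiring item cannot be withheld in this way, and many bidders may report the same deadline. Azar et al.\ \cite{AKL15} study scheduling with commitments for jobs with slack, where a job is first admitted in a simulation and is executed later. Our separation between winning and being served is similar in spirit. Posted prices give strong guarantees for much richer valuations, but they use priors, samples or a random order of arrival \cite{FGL15,DKL20,RS26}.

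From Babaioff, Blumrosen and Roth \cite{BBR09} we take the principle of a bid-independent item and threshold, and the equal-revenue distribution of values, both used in Section~\ref{sec:eager}. Their mechanism for stochastic supply stops selling where the hazard rate reaches $1/s$, and their hard supply distribution has tail $1/s$. The rate at which our prices may fall has a similar form. The estimate in Lemma~\ref{lem:busy} is a discrete form of the classical bound on the Marcinkiewicz integral (see \cite{Ste70}).

\vspace{2mm}
Section~\ref{sec:model} defines the model. Section~\ref{sec:eager} treats eager mechanisms, and Section~\ref{sec:main} presents the constant approximation. Three technical lemmas are proved in the appendix.

\section{Model and Definitions}
\label{sec:model}

Time consists of slots $1,\ldots,m$, and item $y$ can be allocated only in slot $y$. There are finitely many bidders, each with a fixed identity. The \emph{type} of bidder $i$ consists of an arrival $a_i$, a deadline $d_i$ with $a_i\le d_i\le m$, and a value $v_i\ge0$. He obtains $v_i$ from an item in $[a_i,d_i]$ and nothing from any other item. His utility is the value he obtains minus his payment.

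A bidder may report any type $(a',d',v')$ with $a'\ge a_i$, since he cannot act before he arrives. The mechanism learns of him and of his report at the start of slot $a'$. It gives each bidder at most one item, which must lie in his reported interval. Losers pay nothing, and winners pay at most their reported values. A mechanism is \emph{prompt} if each winner's payment is determined when he receives his item.

\begin{definition}
A deterministic mechanism is \emph{truthful} if, whatever the other bidders report, each bidder maximizes his utility by reporting his type. A randomized mechanism is truthful if it is a distribution over deterministic truthful mechanisms.
\end{definition}

The \emph{welfare} of an allocation is the total value of the bidders served within their intervals. We write $\OPT$ for the largest welfare of any allocation.

\begin{definition}
A mechanism achieves an \emph{$\alpha$-approximation} if, for every profile of types fixed in advance and reported truthfully, its expected welfare is at least $\OPT/\alpha$.
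\end{definition}

Intervals are sets of integers, and logarithms are to base $2$.

\section{Eager Mechanisms}
\label{sec:eager}

\begin{definition}
A deterministic mechanism is \emph{eager} if the following holds for every bidder and all reports of the others. If he wins with the report $(a,d,v)$, then with any report $(a,d',v)$, $d'\ge d$, he is served no later than slot $d$. A randomized mechanism is eager if every mechanism in its support is.
\end{definition}

Eager mechanisms have the structure that \cite{BBR09} found for online supply.

\begin{lemma}
\label{lem:bin}
Fix a deterministic truthful eager mechanism, a bidder, his arrival and the other reports. Unless the bidder can never win, there are a slot $y$ and a threshold $p$ with two properties. He wins only if $d\ge y$ and $v\ge p$, and he receives item $y$ whenever $d\ge y$ and $v>p$.
\end{lemma}

\begin{proof}
Consider a deadline $d$ with which he can win. By truthfulness, all winning values pay the same price $p(d)$, and every value above $p(d)$ wins. Let $y$ be the smallest such deadline, and put $p=p(y)$.

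Suppose that some report with deadline $d$ is served in slot $y'$. A bidder with deadline $y'$ and a large value can imitate it. He must therefore win when truthful, and pay no more. Hence $y'\ge y$ and $p(y')\le p(d)$.

Now let $d\ge y$ and $v>p$. By eagerness the bidder is served by slot $y$, and so exactly in slot $y$. It follows that $p\le p(d)$. Thus every winning value is at least $p$.
\end{proof}

\begin{theorem}
No truthful eager mechanism achieves an $o(\log m/\log\log m)$ approximation, even if all bidders are known to arrive in slot $1$.
\end{theorem}

\begin{proof}
It suffices to give a distribution over profiles on which every deterministic truthful eager mechanism does badly. Let $L=\lfloor\log m\rfloor+1$ and take $n=2^L-1$ bidders. Each independently belongs to class $j\in\{0,\ldots,L-1\}$ with probability $2^j/n$. Class $j$ has value $2^{-j}$ and deadline $2^j$.

For $j\ge3$, Chebyshev's inequality shows that class $j$ has at least $2^{j-1}$ members with probability at least $1/2$. They can be served in the slots $(2^{j-1},2^j]$. Hence $\E[\OPT]\ge(L-3)/4$.

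Condition on the types of all bidders except $i$, and let $y_i$ and $p_i$ be given by Lemma~\ref{lem:bin}. Let $h_i$ be the number of classes with deadline at least $y_i$ and value above $p_i$, or $0$ if $i$ can never win. At most $h_i+1$ classes can win, and each contributes at most $1/n$ to the expected welfare. Moreover, $i$ receives item $y_i$ with probability at least $y_i(2^{h_i}-1)/n$.

Give item $y$ the weight $1/y$. Only the first $2^{L-1}$ items can be sold, and their total weight is at most $L$. Therefore
\[
\frac1n\sum_{i}\E\bigl[2^{h_i}-1\bigr]\le L .
\]
By Jensen's inequality, the expected welfare is at most $\frac1n\sum_i\E[h_i+1]\le1+\log(L+1)$.
\end{proof}

\section{A Constant Approximation}
\label{sec:main}

Our mechanism auctions \emph{tickets} at a small constant rate, and guarantees an item to every ticket holder. Each bidder faces a personal price that does not depend on his report. If he wins, he pays the lowest price in his interval. To prevent him from overstating his deadline, we must serve him no earlier than the time at which this lowest price occurs. If prices could reach a new low at any time, all ticket holders would have to wait until their deadlines, and we could not serve them all.

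We therefore let a price fall only to a level that it has had recently, where the meaning of ``recently'' is random. A price that has been high for $g$ rounds recovers with probability about $18/g$ per round. This rate is high enough that little welfare is lost. It is also low enough that the possible new lows of a ticket holder are sparse, which usually leaves a long interval between the last of them and his deadline.

Two safeguards complete the design. We forbid long-range drops just before a deadline that many ticket holders share. We also forbid any drop whose promise we could not keep.

\subsection{The Mechanism}

\paragraph{Rounds and randomness.}
Let $K=5\cdot10^6$, and draw $\theta$ uniformly from $\{1,\ldots,K+1\}$. \emph{Round} $t\ge1$ consists of the \emph{spot slot} $z_t=\theta+(t-1)(K+1)$ and the $K$ \emph{reserve slots} that follow it. Rounds are also defined beyond slot $m$, where nothing is sold. For each bidder identity $i$ and each round $t$ we independently draw
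\begin{itemize}
\item a \emph{marker} $\sigma_{i,t}$, uniform among the reserve slots of round $t$, and
\item an integer \emph{reach} $\rho_{i,t}$, with $\Pr[\rho_{i,t}\ge g]=\min\{1,18/g\}$ for all integers $g\ge1$.
\end{itemize}

\paragraph{Tickets and crowded rounds.}
Each round issues at most one ticket. Let $w_t$ be the reported value of the bidder who gets the ticket of round $t$, or $0$ if nobody does. A ticket whose holder reported deadline $d$ \emph{expires} in the last round $e$ with $z_e<d$ (and $e=0$ if there is none).

Let $1\le s<t$ and $D=t-s$. Round $t$ is \emph{crowded at $s$} if, for some integer $1\le y\le D$, at least $100\sqrt{yD}$ of the tickets issued in rounds $[s-D,s)$ expire in $[t,t+y)$. This is determined before round $s$ begins. Round $t$ is never crowded at $t$. Let $\lambda_t$ be the last $s$ at which $t$ is crowded, or $0$ if there is none.

\paragraph{Reservations and full slots.}
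A ticket holder who is not served at once gets a \emph{reservation}. Its \emph{window} is a stretch of consecutive reserve slots, where spot slots are skipped. A stretch $J$ is \emph{tight} if it contains the windows of at least $|J|$ of the reservations made so far, served or not. A slot is \emph{full} if it lies in a tight stretch. A full slot stays full.

\paragraph{Personal prices.}
If $\sigma_{i,t}$ is full at the start of round $t$, let $W_{i,t}=\{t-1\}$. Otherwise let
\[
W_{i,t}=\bigl[\max\{\lambda_t,\,t-\rho_{i,t}\},\ t-1\bigr].
\]
Starting from $\pi_{i,0}=0$, define
\[
f_{i,t}=\min_{s\in W_{i,t}}\pi_{i,s},\qquad \pi_{i,t}=\max\{f_{i,t},\,w_t\}.
\]
We always have $t-1\in W_{i,t}$, and so $f_{i,t}\le\pi_{i,t-1}$. These numbers depend only on the history of tickets and reservations and on the coins of $i$. In particular, they are defined before $i$ arrives, and in runs in which he takes no part.

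\begin{center}
\fbox{\begin{minipage}{0.93\textwidth}
\textbf{LookBack}:
\begin{enumerate}
\item In the spot slot $z_t$, consider the bidders $i$ who have no ticket and whose reports satisfy $a_i\le z_t\le d_i$. The \emph{floor} of $i$ is $f_{i,t}$ if $\sigma_{i,t}\le d_i$, and $\pi_{i,t-1}$ otherwise. Among the bidders whose values strictly exceed their floors, give a ticket to the highest. Break ties by a fixed order on identities.
\item Suppose that $i$ gets the ticket. Call a round $u\ge t$ a \emph{stop} if $\sigma_{i,u}\le d_i$, $\rho_{i,u}>u-t$, the slot $\sigma_{i,u}$ is not currently full, and $u$ is not crowded at $t$.

If there is no stop, set $r_i=z_t$ and give $i$ the item $z_t$. Otherwise set $r_i=\sigma_{i,u}$ for the last stop $u$, and make a reservation whose window consists of the reserve slots in $[r_i,d_i]$.
\item In a reserve slot, consider the unserved reservations whose windows contain the slot. Serve one whose window ends first.
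\item When $i$ is served, charge him $P_i(a_i,r_i)$, as defined in (\ref{eq:price}).
\end{enumerate}
\end{minipage}}
\end{center}

To define the payment, consider the \emph{run without $i$}: the execution of steps 1--3 with the same coins and with the report of $i$ deleted. Using the quantities of that run, let
\begin{equation}
\label{eq:price}
c_{i,t}(d)=\begin{cases}\pi_{i,t}&\text{if }\sigma_{i,t}\le d,\\ \max\{\pi_{i,t-1},w_t\}&\text{otherwise,}\end{cases}
\qquad
P_i(a,d)=\min_{t:\ a\le z_t\le d}c_{i,t}(d).
\end{equation}
An empty minimum is $\infty$. Thus $c_{i,t}(d)$ is the larger of $w_t$ and the floor that $i$ would have with deadline $d$. It is non-increasing in $d$, so $P_i(a,d)$ can only fall when the interval $[a,d]$ grows. The function $P_i$ does not depend on the report of $i$.

\begin{theorem}
\label{thm:main}
LookBack is truthful and prompt, and achieves a $10^{11}$-approximation to social welfare.
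\end{theorem}

Promptness is immediate: $P_i(a_i,r_i)$ depends only on reports made by slot $r_i$, and $i$ is not served before $r_i$. Reaches above $m$ all have the same effect, and each step examines polynomially many intervals, so the running time is polynomial. We prove truthfulness next, and then the approximation guarantee.

\subsection{Truthfulness}

Throughout this subsection the coins are fixed arbitrarily.

\begin{lemma}
\label{lem:feasible}
Every ticket holder $i$ is served in $[r_i,d_i]$.
\end{lemma}

\begin{proof}
No stretch $J$ ever contains more than $|J|$ windows. Indeed, if a new window lies in $J$, then $J$ contains its first slot. That slot was not full, so $J$ was not tight.

Suppose that a reservation whose window ends in slot $y$ is never served. Call a reservation \emph{urgent} if its window ends by $y$. Slot $y$ serves an urgent reservation. Let $J$ be the longest stretch ending at $y$ in which every slot does so. Consider the $|J|$ reservations served in $J$, together with the unserved one. If one of their windows began before $J$, the reserve slot preceding $J$ would also have served an urgent reservation. So $J$ contains $|J|+1$ windows, a contradiction.
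\end{proof}

\begin{lemma}
\label{lem:critical}
Let $i$ report $(a,d,v)$. Until he gets a ticket, the tickets and reservations are those of the run without $i$. He gets a ticket if $v>P_i(a,d)$, and only if $v\ge P_i(a,d)$.
\end{lemma}

\begin{proof}
The first claim follows by induction on the rounds, since a bidder without a ticket has no effect on steps 1--3. Consider a round $t$ with $a\le z_t\le d$ that $i$ enters without a ticket. His highest competitor in step 1, if there is one, has the value $w_t$ of the run without $i$. So he gets the ticket if $v>c_{i,t}(d)$, and only if $v\ge c_{i,t}(d)$.
\end{proof}

The next lemma says that a winner's price is final by the time he can be served.

\begin{lemma}
\label{lem:final}
If $i$ reports $(a,d,v)$ and gets a ticket, then $P_i(a,r_i)=P_i(a,d)$.
\end{lemma}

\begin{proof}
We drop the subscript $i$, and all prices refer to the run without $i$. Let $t$ be the round of the ticket, and put $p=P(a,r)$. Monotonicity gives $p\ge P(a,d)$. We show by induction on $u$ that $c_u(d)\ge p$ whenever $a\le z_u\le d$.

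If $\sigma_u\le r$, then $c_u(d)=c_u(r)\ge p$. Otherwise $u\ge t$ and $u$ is not a stop. The two runs agree at the start of round $t$. Hence a marker that was full in step 2 is full from then on in the run without $i$, and the same rounds are crowded at $t$ in both runs.

Suppose that $u=t$. Then $r=z_t$, and $\sigma_t$ is either later than $d$ or full. In both cases the floor is $\pi_{t-1}$, so $c_t(d)=c_t(r)\ge p$.

Suppose that $u>t$. Every $s\in[t,u)$ has $\sigma_s<z_u\le d$, so $\pi_s=c_s(d)\ge p$ by induction. If $\sigma_u$ is later than $d$ or was full, the floor in round $u$ is $\pi_{u-1}\ge p$. In the remaining cases $\rho_u\le u-t$ or $\lambda_u\ge t$. Then $W_u\subseteq[t,u)$, and the floor is again at least $p$. Hence $c_u(d)\ge p$.
\end{proof}

\begin{lemma}
\label{lem:truthful}
LookBack is truthful.
\end{lemma}

\begin{proof}
Let $(a,d,v)$ be the type of $i$. By the three preceding lemmas, a winner never pays more than his reported value, and the truthful report gives $i$ the utility $\max\{0,\,v-P_i(a,d)\}$.

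Consider any report $(a',d',v')$ with $a'\ge a$. Payments are non-negative, so it gives positive utility only if $i$ is served by slot $d$. In that case $r_i\le d$, and he pays $P_i(a',r_i)\ge P_i(a,d)$.
\end{proof}

\subsection{The Approximation Guarantee}

Fix $\theta$ and a value level $x\ge0$. For a given run, let
\[
B=\{t: w_t>x\}.
\]
We will show that a personal price is unlikely to exceed $x$, except in $O(|B|)$ rounds. A bidder of value above $x$ whose optimal item is the spot slot of any other round is then likely to win.

A \emph{cell} is an interval $C=[b,b+N)$, where $N\ge1$ is a power of $4$ and $b\ge0$ is a multiple of $N$. Any two cells are nested or disjoint. The \emph{test interval} of $C$ is the set of rounds $C^+=[b+2N,b+3N)$. A price that rose during $C$ has a good chance to recover during $C^+$, unless one of three obstacles intervenes. The first is crowding, which is always limited.

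\begin{lemma}
\label{lem:crowd}
In every run and for every cell $C=[b,b+N)$, fewer than $0.21N$ rounds $u\in C^+$ are crowded at some $s\in[b,u)$.
\end{lemma}

The second obstacle is a shortage of slots. Call $C$ \emph{jammed} if at least $KN/64$ reserve slots in the rounds of $C^+$ are full at the end of the run.

\begin{lemma}
\label{lem:jam}
For any fixed reports, a cell of size $N$ is jammed with probability at most $\exp(-100N)$.
\end{lemma}

The third obstacle is competition. Call $C$ \emph{busy} if $|B\cap[b,b+3N)|\ge N/4$. To measure the effect of busy and jammed cells on a round $t\ge0$, define
\[
\Phi_B(t)=144\sum_{\substack{C\text{ busy}\\ \max C\le t}}\Bigl(\frac{|C|}{t-\min C+1}\Bigr)^2,
\qquad
\Psi(t)=144\sum_{\substack{C\text{ jammed}\\ \max C\le t}}\Bigl(\frac{|C|}{t-\min C+1}\Bigr)^2 .
\]
The function $\Phi_B$ depends only on the set $B$.

\begin{lemma}
\label{lem:busy}
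For every finite set $B$, at most $9240|B|$ integers $t\ge0$ have $\Phi_B(t)>1/4$.
\end{lemma}

Lemmas \ref{lem:crowd}, \ref{lem:jam} and \ref{lem:busy} are proved in Appendix~\ref{app}. Among the cells of size $N$ with $\max C\le t$, the $k$th latest has $t-\min C+1\ge kN$. Lemma~\ref{lem:jam} therefore gives, for every $t$,
\begin{equation}
\label{eq:psi}
\E[\Psi(t)]\le144\sum_{N\ge1}\exp(-100N)\sum_{k\ge1}k^{-2}<\frac14 .
\end{equation}

\begin{lemma}
\label{lem:recover}
Fix a bidder $i$ and the coins of all other bidders. Let $B$, $\Psi$ and $\pi_{i,t}$ refer to the run without $i$. Then for every $t\ge0$, over the coins of $i$,
\[
\Pr[\pi_{i,t}>x]\le\Phi_B(t)+\Psi(t).
\]
\end{lemma}

\begin{proof}
The tickets and reservations of the run without $i$ are now fixed, and we drop the subscript $i$. Call a cell \emph{bad} if it is busy or jammed. For a cell $C=[b,b+N)$, call $u\in C^+$ \emph{usable} if $u\notin B$ and $u$ is not crowded at any $s\in[b,u)$. Say that $C$ \emph{succeeds} if some usable $u$ has $\rho_u\ge3N$ and a marker $\sigma_u$ that never becomes full. Otherwise $C$ \emph{fails}.

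We first show that a cell that is not bad fails with probability at most $1/16$. By Lemma~\ref{lem:crowd}, it has more than $(1-0.21-0.25)N=0.54N$ usable rounds. If $N\le4$, the condition $\rho_u\ge3N$ always holds, and the marker of any one usable round becomes full with probability less than $N/64\le1/16$. If $N\ge16$, let $\phi_u$ be the fraction of the reserve slots of round $u$ that never become full. Over the usable rounds we have $\sum_u\phi_u\ge0.54N-N/64\ge N/2$. The failure probability is therefore
\[
\prod_{u\text{ usable}}\Bigl(1-\frac6N\,\phi_u\Bigr)\le\exp(-3)<\frac1{16}.
\]

Now suppose that $\pi_t>x$, and let $s\ge0$ be the last index before $t$ with $\pi_s\le x$. Since $f_{s+1}\le\pi_s\le x$, we have $s+1\in B$. In particular, the cell $\{s+1\}$ is busy.

Every cell $C=[b,b+N)$ that contains $s+1$ and has $\max C^+\le t$ must fail. Indeed, suppose that it succeeds through $u$. Since $b-1\le s$, we have $\lambda_u\le s$ and $u-\rho_u\le s$. Also $s<u$, and $\sigma_u$ is not full. Hence $s\in W_u$ and $f_u\le x$. As $u\notin B$, we get $\pi_u\le x$, although $s<u\le t$. This is a contradiction.

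For a cell $C$ with $\max C\le t$, let $\mathcal A(C)$ be the family of cells $C'\supsetneq C$ with $3|C'|\le t-\min C+1$. Their test intervals all end by round $t$. Take $C$ to be the largest bad cell that contains $s+1$ and has $\max C\le t$. Then no cell in $\mathcal A(C)$ is bad, and all of them fail.

It remains to bound the probability of this last event for a fixed bad cell $C$. The test interval of $C'\in\mathcal A(C)$ lies strictly between $\min C+|C'|$ and $\min C+3|C'|$. These intervals are disjoint, so the failures are independent. With $h=|\mathcal A(C)|$ we have $3\cdot4^{h+1}|C|>t-\min C+1$. The probability is thus at most
\[
16^{-h}\le144\Bigl(\frac{|C|}{t-\min C+1}\Bigr)^2 .
\]
A union bound over the bad cells completes the proof.
\end{proof}

We can now finish the proof of the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Truthfulness is Lemma~\ref{lem:truthful}. Fix an optimal allocation, and then condition on $\theta$. Let $O_x$ be the set of bidders $i$ with $v_i>x$ whose optimal item is a spot slot $z_{t_i}$. The rounds $t_i$ are distinct. Write $B_x$ for the set $B$ in the actual run, and $B_x^{-i}$ for the same set in the run without $i$. For a finite set $B$ let
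\[
X(B)=B\cup\{t\ge1:\Phi_B(t-1)>1/4\}.
\]
By Lemma~\ref{lem:busy}, $|X(B)|\le9241|B|$.

Suppose that $i\in O_x$ loses. By Lemma~\ref{lem:critical} we have $B_x=B_x^{-i}$ and, in the run without $i$,
\[
x<v_i\le P_i(a_i,d_i)\le\max\{\pi_{i,t_i-1},\,w_{t_i}\}.
\]
So either $t_i\in X(B_x)$, or else both $t_i\notin X(B_x^{-i})$ and $\pi_{i,t_i-1}>x$. The second event concerns only the run without $i$. By Lemma~\ref{lem:recover}, and by (\ref{eq:psi}) applied to that run, its probability is at most $1/4+1/4$. Therefore
\[
\Pr[i\text{ wins}]+\Pr[t_i\in X(B_x)]\ge\frac12 .
\]
At most $|B_x|$ members of $O_x$ win. Summing over $i\in O_x$ gives
\[
|O_x|\le2\cdot9242\cdot\E|B_x|.
\]

Every ticket holder is served in time, so the welfare of LookBack is $\sum_tw_t=\int_0^\infty|B_x|\,dx$. Each slot is a spot slot with probability $1/(K+1)$, so $\E_\theta\int_0^\infty|O_x|\,dx=\OPT/(K+1)$. The approximation ratio is thus at most $18484(K+1)<10^{11}$.
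\end{proof}

\appendix
\section{Proofs}
\label{app}

\subsection{Proof of Lemma~\ref{lem:crowd}}

\begin{proof}
Consider the tickets issued in rounds $[b-3N,b+3N)$. There are at most $6N$ of them. Let a ticket that is issued in round $g$ and expires in round $e>g$ place the weight
\[
\frac1{\sqrt{(e-g)(e-u+1)}}
\]
on each round $u\in(g,e]$. Since $\sum_{k=1}^{n}k^{-1/2}\le2\sqrt n$, each ticket places weight at most $2$ in all. The total weight is at most $12N$.

Suppose that $u\in C^+$ is crowded at $s\in[b,u)$. Let $D=u-s<3N$, and let $y\le D$ be as in the definition of crowding. Then at least $100\sqrt{yD}$ tickets have $g\in[s-D,s)$ and $e\in[u,u+y)$. They are among the tickets considered, and each has $e-g\le3D$ and $e-u+1\le y$. So $u$ receives weight at least $100/\sqrt3$. The number of such rounds is at most $12\sqrt3\,N/100<0.21N$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:jam}}

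For an interval $I$ of rounds, let $\Lambda(I)$ be the final number of reservations whose windows lie within the rounds of $I$. We first show that the crowding rule keeps this number small.

\begin{lemma}
\label{lem:load}
For any fixed reports and any interval $I$ of $n$ rounds,
\[
\Pr[\Lambda(I)\ge26000n]\le\exp(-3000n).
\]
\end{lemma}

\begin{proof}
Consider a reservation counted by $\Lambda(I)$. Suppose that it is made in round $s$ and that its last stop is $u$. Then $u\in I$, and its ticket expires in $[u,u+n)$. At most $2n$ of these reservations have $u-s<n$, since each round issues at most one ticket.

Call a pair $(s,u)$ \emph{exposed} if $u\in I$, $u-s\ge n$, round $s$ issues a ticket that expires in $[u,u+n)$, and $u$ is not crowded at $s$. Let $Y_s=1$ if the bidder $i$ who gets the ticket of round $s$ has $\rho_{i,u}>u-s$ for some exposed pair $(s,u)$, and let $Y_s=0$ otherwise. Then
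\[
\Lambda(I)\le2n+\sum_sY_s .
\]

Reveal the coins as follows. At the start of round $s$, reveal the markers and reaches of all bidders for that round. Once a bidder gets a ticket, reveal all his remaining coins. The winner of round $s$ and the exposed pairs $(s,u)$ are determined before any of the winner's later reaches is revealed. Conditioned on everything revealed up to that moment, $Y_s=1$ with probability at most
\[
\mu_s=\sum_{u:\ (s,u)\text{ exposed}}\frac{18}{u-s}.
\]

We claim that $\sum_s\mu_s\le12500n$ in every run. Fix $u\in I$ and $k\ge0$, and consider the exposed pairs $(s,u)$ with $2^kn\le u-s<2^{k+1}n$. If there are any, let $s^*$ be the latest such $s$, and put $D=u-s^*\ge n$. All the other such $s$ lie in $[s^*-D,s^*)$. Since $u$ is not crowded at $s^*$, taking $y=n$ shows that the number of these pairs is at most
\[
1+100\sqrt{nD}\le200\cdot2^{k/2}n .
\]
Each of them contributes at most $18/(2^kn)$. Summing over $k$ and $u$ gives
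\[
\sum_s\mu_s\le3600\,n\sum_{k\ge0}2^{-k/2}\le12500n .
\]

The conditional expectation of $\exp(Y_s)$ is at most $1+1.72\mu_s\le\exp(1.72\mu_s)$. Applying this round by round yields $\E[\exp(\sum_sY_s-1.72\sum_s\mu_s)]\le1$. Hence $\E[\exp(\sum_sY_s)]\le\exp(21500n)$. By Markov's inequality, $\sum_sY_s\ge25998n$ with probability at most $\exp(-3000n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:jam}]
Suppose that $C$ is jammed. For each full slot in the rounds of $C^+$, choose a tight stretch that contains it, and let $U$ be the union of these stretches. Let $I$ be the smallest interval of rounds that contains both $C^+$ and $U$, and put $n=|I|$.

Apart from the first and last rounds of $I$, every round of $I\setminus C^+$ has all its reserve slots in $U$. Using $N+2\le3N$, we get
\[
|U|\ge\frac{KN}{64}+K\max\{0,\,n-N-2\}\ge\frac{Kn}{192}\ge26000n .
\]
By Lemma~\ref{lem:feasible}, every reservation is served inside its window. So every slot of a tight stretch serves a reservation whose window lies in that stretch. It follows that $\Lambda(I)\ge|U|\ge26000n$.

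At most $n$ intervals of length $n$ contain $C^+$. By Lemma~\ref{lem:load}, $C$ is jammed with probability at most $\sum_{n\ge N}n\exp(-3000n)\le\exp(-100N)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:busy}}

\begin{proof}
There are finitely many busy cells. Let $Z$ be the union of the intervals $[b,b+3N)$ over all busy cells $[b,b+N)$. The set $B$ has density at least $1/12$ in each of these intervals. A minimal subfamily with union $Z$ covers each point at most twice, so $|Z|\le24|B|$. The maximal busy cells are disjoint and lie in $Z$, so their sizes also sum to at most $24|B|$.

Let $t\notin Z$, and let $C$ be a busy cell with $\max C\le t$. Let $Q$ be the maximal busy cell that contains $C$. Since $t\ge\min Q$ and $t\notin Z$, we have $t\ge\min Q+3|Q|$. Hence
\[
t-\min C+1\ \ge\ t-\max Q\ >\ 2|Q| .
\]
The cells $C\subseteq Q$ satisfy $\sum_C|C|^2\le\frac43|Q|^2$. Summing over the maximal busy cells $Q$, we obtain
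\[
\sum_{t\notin Z}\Phi_B(t)\le144\sum_Q\frac43|Q|^2\sum_{k>2|Q|}\frac1{k^2}\le96\sum_Q|Q|\le2304|B| .
\]
Thus at most $9216|B|$ integers outside $Z$ have $\Phi_B(t)>1/4$. Adding $|Z|\le24|B|$ proves the lemma.
\end{proof}

\end{document}
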